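\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\A{\mathbb{A}}
\def\GL{\mathrm{GL}}
\def\tr{\mathrm{tr}\,}
\def\Irr{\mathrm{Irr}}
\def\Ind{\mathrm{Ind}}
\def\End{\mathrm{End}}
\def\inv{\mathrm{inv}}
\def\disc{\mathrm{disc}}
\def\bdd{\mathrm{bdd}}
\def\cT{\mathcal{T}}
\def\cH{\mathcal{H}}
\def\<{\langle}
\def\>{\rangle}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\numberwithin{equation}{subsection}

\title{Inner Forms of Unitary Groups: the Generic Classification without the Local Intertwining Relation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents
\bigskip

This paper gives a short derivation of the endoscopic classification for inner forms of unitary groups from the classification for the quasi-split form. The result is due to Kaletha, Minguez, Shin and White \cite{KMSW}. Their main local theorem (Theorem 1.6.1 there) sorts the tempered representations into packets which satisfy the endoscopic character identities. Their main global theorem (Theorem 1.7.1 there) is the multiplicity formula for the discrete automorphic spectrum. They prove both for generic parameters, and the second only for pure inner twists. We recover these results as Theorems \ref{thm:local} and \ref{thm:global}. Our global argument applies to every inner twist, so it also covers the unitary groups of division algebras. As far as we know this case was still open, cf.\ the introduction of \cite{AKMS}.

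The proof in \cite{KMSW} follows Arthur \cite{Art13} and is built around the local intertwining relation. It requires a normalization of intertwining operators on inner forms, a computation on $U(3,1)$, and several families of globalizations. Two shorter routes to parts of the result have been found since. Moeglin and Renard \cite{MR}, whose work is the closest to ours, obtain the $p$-adic classification from a global positivity argument followed by local harmonic analysis. Already for the discrete series, the local part uses the spectral transfer theorem, the compatibility of transfer with Jacquet modules, and the compatibility of endoscopic transfer with the elliptic inner product. Their global statement excludes the parameters which come from a Levi subgroup. Chen and Zou \cite{CZa,CZb} construct the packets and prove the multiplicity formula for pure inner twists by the theta correspondence, a method which does not give the character identities.

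We make the same standing assumptions as \cite{KMSW}, namely Mok's results on quasi-split unitary groups \cite{Mok} and the stabilization of the trace formula. See \cite{AGIKMS,HD} for recent work on their foundations. No result of \cite{KMSW,MR,CZa,CZb} is used.

We now describe the argument. Let $\phi$ be a bounded parameter over a $p$-adic field and $\chi$ a character of its component group. The character identities dictate the character $\Theta(\phi,\chi)$ of the representation to be attached to $(\phi,\chi)$: it is a Fourier coefficient of endoscopic transfers. We prove three things.
\begin{enumerate}
\item[(i)] Each $\Theta(\phi,\chi)$ is the character of a unitary representation.
\item[(ii)] No $\Theta(\phi,\chi)$ is zero.
\item[(iii)] The commuting algebra of $\bigoplus_\chi\Theta(\phi,\chi)$ has dimension equal to the number of summands.
\end{enumerate}
Together they force the summands to be irreducible and distinct. Statement (i) and the idea of its proof are taken from \cite[\S3.2]{MR}, which adapts \cite[Ch.~6]{Art13}. Statement (ii) is Fourier analysis on the first cohomology group of an elliptic torus. The main local simplification is (iii), which involves no proper endoscopic group of the inner form. Once (i) is known, the Plancherel formula of the quasi-split group transfers to a \emph{positive} expansion of $f(1)$ on the inner form, which must be the Plancherel formula of that group. Square-integrability, exhaustion and the orders of all $R$-groups can be read off from it. Plancherel formulas of inner forms have been compared before, by Shahidi \cite[\S9]{Sha90} and by Aubert and Plymen \cite{AP}, and Choiy and Goldberg \cite{CG} transfer $R$-groups through Plancherel measures. Those works start from a correspondence of discrete series, whereas here the comparison produces one.

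Globally, the intertwining relation serves in \cite{KMSW} to show that non-discrete parameters do not contribute to the discrete spectrum. We observe instead that a repeated summand in a generic parameter would give an Eisenstein series a double pole. Bounding the poles of $L$-functions in this way goes back to Langlands \cite{Lan71}. Soudry \cite{Sou} uses simplicity of poles to a similar end for globally generic representations of quasi-split groups.

Chapters 0 and 1 fix notation, list the results we import, and state the theorems. Chapter 2 extracts one identity from the trace formula. Chapter 3 proves (i)--(iii) and the local theorem, and Chapter 4 proves the global theorem.

Two things are not done here. We neither use nor reprove the local intertwining relation for inner forms \cite[Thm.~2.6.2]{KMSW}, which carries information beyond the classification. We also do not treat non-generic parameters. These are deferred to a sequel in \cite{KMSW}, apart from the local case of inner forms of $\GL_N$, which is deduced there from results of Badulescu and Renard.

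\setcounter{section}{-1}
\section{Chapter 0: Unitary groups and their inner twists}

\subsection{Notation}

All fields have characteristic zero. Let $F$ be a local or global field with absolute Galois group $\Gamma$, and let $E$ be a quadratic $F$-algebra, which is a field if $F$ is global. Let $G^*=U(N)$ be the associated quasi-split unitary group. Its standard pinning and an additive character fix a Whittaker datum. We write $\cH(G)$ for the Hecke algebra of a group $G$, and $e(G)$ for its Kottwitz sign. Parabolic induction is normalized, and we often identify a representation with its character.

Suppose that $E$ is a local field, with Langlands group $L_E$. For a $k$-dimensional representation $\tau$ of $L_E$, let $\tau^\star$ be its conjugate dual. Let $\pi_\tau$ be the representation of $\GL_k(E)$ induced from the essentially square-integrable representations attached to the irreducible summands of $\tau$. For an inner twist $G$ of $U(N)$ we write $\pi_\tau\rtimes\Theta$ for the distribution induced from $\pi_\tau\otimes\Theta$ on a Levi subgroup $\GL_k(E)\times G_0$. It depends on $\tau$ only through $\tau\oplus\tau^\star$, and it is understood to be zero if $G$ has no such Levi subgroup.

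\subsection{Extended pure inner twists}\label{sub:twists}

Every inner twist $(G,\xi)$ of $G^*$ extends to an extended pure inner twist $(G,\xi,z)$, where $z$ is a basic cocycle in the sense of Kottwitz \cite{Kot14}. If $F$ is local, $z$ defines a character $\chi_z$ of $Z(\hat G)^\Gamma$. We recall the standard description, for which see \cite{Kot86,Kot14}.
\begin{itemize}
\item If $E$ is a local field, then $z\in H^1(F,G^*)$ and $Z(\hat G)^\Gamma=\{\pm1\}$. If moreover $F$ is $p$-adic, there are two classes $z$, distinguished by $\chi_z$. A Levi subgroup $\prod_i\GL_{k_i}(E)\times U(N_0)$ transfers to the nontrivial twist if and only if $N_0>0$.
\item If $E=F\times F$, then $\chi_z(t)=t^d$ for an integer $d$. A Levi subgroup $\prod_i\GL_{n_i}$ transfers if and only if $N\mid n_id$ for all $i$. In that case $z$ comes from the twist of this subgroup with character $\prod_i t_i^{n_id/N}$.
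\item If $F$ is global, then $\prod_v\chi_{z_v}(-1)=1$ and $\prod_ve(G_v)=1$. Conversely, local pure inner twists $z_v$ which are almost all trivial and satisfy the first relation come from a global pure inner twist.
\item If $F$ is global, $G$ is the unitary group of a Hermitian space over a division algebra $D$ with center $E$. Its Levi subgroups have the form $\prod_j\GL_{k_j}(D)\times G_0$, where $G_0$ is an inner twist of some $U(N_0)$.
\end{itemize}

\section{Chapter 1: Parameters and the statement of results}

\subsection{Local parameters and their transfer}\label{sub:localpar}

Let $F$ be local. We write $\Phi(N)\supset\Phi_\bdd(N)\supset\Phi_2(N)$ for the sets of all, of bounded, and of bounded discrete $L$-parameters of $G^*$. A parameter $\phi$ is \emph{relevant} if a minimal Levi subgroup through which it factors transfers to $G$. Let $S_\phi$ be its centralizer in $\hat G=\GL_N(\C)$, and put $S_\phi^\natural=S_\phi/(S_\phi\cap\mathrm{SL}_N)^0$. Let $\Irr(S^\natural_\phi,\chi_z)$ be the set of characters of $S_\phi^\natural$ which pull back to $\chi_z$.

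If $E$ is a field, standard base change identifies $\phi$ with a conjugate self-dual representation of $L_E$ of sign $(-1)^{N-1}$ \cite[\S\S4, 8]{GGP}. Call an irreducible summand \emph{good} if it is conjugate self-dual of this sign. The discrete parameters are the multiplicity-free sums of good summands. The group $S_\phi$ has one factor $\mathrm O(m)$ for each good summand of multiplicity $m$, and its other factors are symplectic or general linear. We have $S^\natural_\phi=\pi_0(S_\phi)$.

A pair $(\phi,s)$, with $s\in S_\phi$ semisimple, determines an endoscopic group $H$ and a parameter $\phi^H$ of $H$. We put
\[ \cT(\phi,s)(f)=e(G)\,f^H(\phi^H),\qquad f\in\cH(G). \]
Here $f^H$ is a transfer of $f$, and $f^H(\phi^H)$ is Mok's stable linear form, extended to unbounded parameters by parabolic induction. The transfer factor is the one used in \cite{KMSW} (cf.\ \cite{Kal14,Kal16}):
\begin{equation}\label{eq:tf}
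\Delta_z(\gamma,\delta)=\Delta_1(\gamma,\delta^*)\,\<\inv(\delta^*,\delta),s\>.
\end{equation}
In this formula $\Delta_1$ is the Whittaker normalized factor of $G^*$, and $\delta^*\in G^*(F)$ is stably conjugate to $\delta$. The class $\inv(\delta^*,\delta)$, in the cohomology of the centralizer of $\delta^*$, measures their relative position and maps to $z$. It follows at once that
\begin{equation}\label{eq:equiv}
\cT(\phi,ys)=\chi_z(y)\,\cT(\phi,s),\qquad \cT_{zx}(\phi,s)=\chi_x(s)\,\cT_z(\phi,s)
\end{equation}
for $y\in Z(\hat G)^\Gamma$ and for a central cocycle $x$, where $\chi_x$ is the character of $(\hat G/\hat G_{\mathrm{der}})^\Gamma$ defined by $x$. The next two lemmas are standard.

\begin{lem}\label{lem:descent}
Suppose that $\phi$ and $s$ lie in the $L$-group of a Levi subgroup $M^*$. If $M^*$ transfers to $M\subset G$, then $\cT(\phi,s)$ is induced from the analogous distribution on $M(F)$. Otherwise $\cT(\phi,s)=0$.
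\end{lem}

\begin{proof}
The endoscopic group $H_M$ of $(M^*,s)$ is a Levi subgroup of $H$, and the stable linear form of $\phi^H$ is induced from $H_M$. So only the stable orbital integrals of $f^H$ on $H_M(F)$ matter. If $M^*$ does not transfer, no $G$-regular element of $H_M(F)$ matches an element of $G(F)$, and these integrals vanish.

Otherwise we take $z$ with values in $M^*$. We must see that constant terms commute with transfer, that is, that the factors \eqref{eq:tf} for $G$ and for $M$ agree up to the usual Weyl discriminants. No root outside $M^*$ of a maximal torus of $M^*$ is symmetric. With trivial $\chi$-data and with $a$-data $\pm1$ on these roots, the two factors $\Delta_1$ agree term by term. The remaining factors agree because $\inv(\delta^*,\delta)$ can be computed in $M$. Finally $e(M)=e(G)$.
\end{proof}

\begin{lem}\label{lem:fourier}
There are unique invariant distributions $\Theta(\phi,\chi)$ on $G(F)$ such that
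\begin{equation}\label{eq:fourier}
\cT(\phi,s)=\sum_{\chi\in\Irr(S^\natural_\phi,\chi_z)}\chi(s)\,\Theta(\phi,\chi)
\end{equation}
for all semisimple $s\in S_\phi$.
\end{lem}

\begin{proof}
Suppose first that $E$ is a field. By \eqref{eq:equiv} it suffices to show that $\cT(\phi,s)$ depends only on the image of $s$ in the finite abelian group $S^\natural_\phi$. Split off from $\phi$ a maximal $s$-stable isotropic subrepresentation $\tau$, together with an $s$-stable dual to it. This gives $\phi=\tau\oplus\phi_0\oplus\tau^\star$ and an element $s_0\in S_{\phi_0}$. Endoscopic transfer for $\GL_k(E)$ is parabolic induction, so Lemma \ref{lem:descent} gives $\cT(\phi,s)=\pi_\tau\rtimes\cT(\phi_0,s_0)$. By maximality $\phi_0$ has only good summands, and on each multiplicity space $s_0$ has only the eigenvalues $\pm1$, each at most once. Which of them occur is determined by the parity of $m$ and the determinant of $s$ in $\mathrm O(m)$. So $(\phi_0,s_0)$ and $\tau\oplus\tau^\star$ depend only on the image of $s$.

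Now let $E=F\times F$. Then $S_\phi=\prod_j\GL_{m_j}(\C)$, where the $j$-th irreducible summand of $\phi$ has dimension $n_j$ and multiplicity $m_j$. The only possible member of $\Irr(S^\natural_\phi,\chi_z)$ is $\chi(s)=\prod_j\det(s_j)^{n_jd/N}$. Its exponents are integers exactly when $\phi$ is relevant. We may conjugate $s$ into the center of a minimal Levi subgroup containing $\phi$. Then Lemma \ref{lem:descent}, with \eqref{eq:equiv} for that subgroup, gives $\cT(\phi,s)=\chi(s)\cT(\phi,1)$ if $\phi$ is relevant and $\cT(\phi,s)=0$ if it is not.
\end{proof}

Suppose that $E$ is a field, that $\phi=\tau\oplus\phi_0\oplus\tau^\star$, and that every good summand of $\phi$ occurs in $\phi_0$. Then $S^\natural_{\phi_0}=S^\natural_\phi$, and Lemma \ref{lem:descent} gives
\begin{equation}\label{eq:ind}
\Theta(\phi,\chi)=\pi_\tau\rtimes\Theta(\phi_0,\chi).
\end{equation}

\subsection{Global parameters}

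Let $F$ be global. We consider formal sums $\psi=\boxplus_i\,\ell_i\rho_i[b_i]$ of total dimension $N$. Here $\rho_i$ is a unitary cuspidal representation of some $\GL_n(\A_E)$, and $\rho[b]$ stands for $\rho|\cdot|^{(b-1)/2}\boxplus\dots\boxplus\rho|\cdot|^{(1-b)/2}$. A conjugate self-dual $\rho$ has sign $\pm$ if $L(s,\rho,\mathrm{As}^\pm)$ has a pole at $s=1$, and the sign of $\rho[b]$ is $(-1)^{b-1}$ times that of $\rho$.

Let $\Psi(N)$ be the set of conjugate self-dual $\psi$ in which every conjugate self-dual summand of sign $(-1)^N$ has even multiplicity. Let $\Psi_2(N)$ be the subset of multiplicity-free sums of conjugate self-dual summands of sign $(-1)^{N-1}$. If $\psi\in\Psi_2(N)$ has $r$ summands, then $S_\psi=\{\pm1\}^r$. We call $\psi$ \emph{generic} if all $b_i$ equal $1$. We use the standard base change throughout; the other embeddings allowed in \cite{KMSW} only twist $\psi$ by a character.

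By the theorem of Jacquet and Shalika \cite{JS}, an isobaric sum of cuspidal representations is determined by its Satake classes at almost all places. Let $L_\psi$ be the sum of the irreducible subspaces of $L^2_\disc(G(F)\backslash G(\A_F))$ whose Satake classes have those of $\psi$ as their base change almost everywhere.

\subsection{Imported results}\label{sub:imports}

Apart from classical facts, which are stated where they are needed, we use the following.
\begin{itemize}
\item[(Q1)] Theorem \ref{thm:local} below holds for the trivial twist. Stable linear forms are compatible with parabolic induction. In the unramified situation the spherical member of a packet corresponds to the trivial character \cite[Thms.~2.5.1, 3.2.1]{Mok}.
\item[(Q2)] For $p$-adic $F$, Harish-Chandra's $\mu$-function of a square-integrable representation of a Levi subgroup of $G^*$ depends only on its parameter. This is contained in the normalization by Artin factors \cite[Prop.~3.3.1]{Mok}.
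\item[(Q3)] A generic $\psi\in\Psi(N)$ has localizations $\psi_v\in\Phi(N)$, with maps $S_\psi\to S_{\psi_v}$. The stable discrete trace formula of $G^*$ is a linear combination of the forms $f(\psi)=\prod_vf_v(\psi_v)$ with $\psi\in\Psi(N)$. The coefficient of a generic $\psi\in\Psi_2(N)$ with $r$ summands is $2^{1-r}$ \cite[Thms.~2.4.10, 5.1.2]{Mok}.
\item[(R)] Theorem \ref{thm:local} holds for $E/F=\C/\R$. This is due to Langlands and Shelstad \cite{She}; see \cite[\S5.6]{Kal16} for the present normalization.
\item[(S)] For each family $c$ of Satake classes, the discrete part of the trace formula satisfies
\[ I^G_{\disc,c}(f)=\sum_H\iota(G,H)\,S^H_{\disc,c}(f^H) \]
\cite{Art03}, \cite[Lem.~3.3.1]{Art13}. (This holds for each value of Arthur's auxiliary parameter $t$, which we suppress.) The sum is over $H=U(a)\times U(b)$ with $a+b=N$ and $a\ge b$. The constant $\iota(G,H)$ is $1$ if $b=0$, is $1/2$ if $a>b>0$, and is $1/4$ if $a=b$. The adelic transfer factor is the product of the local factors \eqref{eq:tf} \cite[Prop.~4.4.1]{Kal18}, \cite{KT}.
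\item[(JL)] Every discrete automorphic representation of $\GL_k(D)$ has the Satake classes of some $\rho[b]$. For every $\rho$ there are $b$ and $k$ such that $\rho[b]$ arises in this way from a \emph{cuspidal} representation \cite{MW89}, \cite[\S18, Prop.~18.2]{BR}. If $D=E$, one takes $b=1$.
\end{itemize}

\subsection{The local theorem}\label{sub:localthm}

\begin{thm}\label{thm:local}
Let $F$ be local and let $(G,\xi,z)$ be an extended pure inner twist of $G^*$. For each $\phi\in\Phi_\bdd(N)$ there are a finite set $\Pi_\phi$ of irreducible tempered representations of $G(F)$ and an injection $\pi\mapsto\<\pi,\cdot\>$ of $\Pi_\phi$ into $\Irr(S^\natural_\phi,\chi_z)$ with the following properties.
\begin{enumerate}
\item For every semisimple $s\in S_\phi$ and every $f\in\cH(G)$,
\[ f^H(\phi^H)=e(G)\sum_{\pi\in\Pi_\phi}\<\pi,s\>\,\tr\pi(f). \]
\item The set $\Pi_\phi$ is nonempty if and only if $\phi$ is relevant. If $F$ is $p$-adic, the injection is bijective. If $F$ is archimedean, it becomes bijective on the disjoint union of the packets over the classes $z'$ with $\chi_{z'}=\chi_z$.
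\item The sets $\Pi_\phi$ partition the tempered dual of $G(F)$, and those with $\phi\in\Phi_2(N)$ partition the discrete series.
\item The central character of each $\pi\in\Pi_\phi$ has parameter $\det\circ\,\phi$.
\item These data depend only on the equivalence class of $(\xi,z)$. Multiplying $z$ by a central cocycle $x$ leaves $\Pi_\phi$ unchanged and multiplies $\<\pi,\cdot\>$ by $\chi_x$.
\end{enumerate}
\end{thm}

Parts 4 and 5 follow from part 1 and the linear independence of characters. For part 5 we use \eqref{eq:equiv}. For part 4 we note that, by the Weyl integration formula, $\cT(\phi,1)$ is a function which equals $e(G)$ times the stable character of $G^*$ on stably conjugate elements. So it transforms under the center as the quasi-split packet does.

If $E=F\times F$ and $\phi$ is relevant, then $\cT(\phi,1)$ is induced from the Jacquet--Langlands transfers of the irreducible summands of $\phi$. For bounded $\phi$ these induced representations are irreducible and give each tempered representation once \cite{DKV,BR}. Lemma \ref{lem:fourier} therefore proves the theorem in this case. In view of (R), it remains to prove parts 1--3 when $E$ is a $p$-adic field.

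Wherever the theorem is known, it extends to an arbitrary $\phi\in\Phi(N)$ by Lemma \ref{lem:descent} and \eqref{eq:ind}. The nonzero $\Theta(\phi,\chi)$ are then standard modules with a common exponent and with pairwise inequivalent tempered data. They form the packet $\Pi_\phi$ of \cite[\S1.6.4]{KMSW}, and the member $\Theta(\phi,\chi)$ has $\<\pi,\cdot\>=\chi$.

\subsection{The global theorem}

\begin{thm}\label{thm:global}
Let $F$ be global, let $(G,\xi)$ be any inner twist of $G^*$, and choose $z$ extending it. Then $L^2_\disc(G(F)\backslash G(\A_F))=\bigoplus_{\psi\in\Psi(N)}L_\psi$. Suppose that $\psi$ is generic.
\begin{enumerate}
\item If $\psi\notin\Psi_2(N)$, then $L_\psi=0$.
\item If $\psi\in\Psi_2(N)$, then $L_\psi$ is the direct sum of the representations $\bigotimes_v\pi_v$ with $\pi_v\in\Pi_{\psi_v}$ such that $\<\pi_v,\cdot\>=1$ for almost all $v$ and $\prod_v\<\pi_v,\cdot\>$ is trivial on $S_\psi$.
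\end{enumerate}
\end{thm}

As in \cite{KMSW}, the standard modules which occur when $\psi_v$ is unbounded are not asserted to be irreducible, and part 2 is understood as an identity of characters.

\section{Chapter 2: A consequence of the trace formula}

\subsection{The contribution of a discrete parameter}

The following computation does not use Theorem \ref{thm:local} for nontrivial $p$-adic twists. Compare \cite{Tai} and \cite[\S2.3]{MR}.

\begin{pro}\label{pro:tf}
Let $F$ be global and let $f=\prod_vf_v\in\cH(G)$.
\begin{enumerate}
\item We have $L^2_\disc(G(F)\backslash G(\A_F))=\bigoplus_{\psi\in\Psi(N)}L_\psi$.
\item If $G$ is anisotropic, then $\tr L_\psi(f)$ is a linear combination of the forms $f^H(\psi^H)$, where $H$ is elliptic and $\psi^H$ has image $\psi$.
\item If $\psi\in\Psi_2(N)$ is generic, then
\begin{equation}\label{eq:global}
\tr L_\psi(f)=\sum_{(\chi_v)}\ \prod_v\Theta(\psi_v,\chi_v)(f_v).
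\end{equation}
The sum is over the families $\chi_v\in\Irr(S^\natural_{\psi_v},\chi_{z_v})$, almost all trivial, whose product is trivial on $S_\psi$.
\end{enumerate}
\end{pro}

\begin{proof}
Fix a family $c$ of Satake classes in $\GL_N$ over $E$. By definition $I^G_{\disc,c}(f)$ is the trace of $f$ on the $c$-part of the discrete spectrum, plus terms attached to proper Levi subgroups $M$. Such a term vanishes unless $c$ comes from the discrete spectrum of $M$. In that case (JL), together with part 1 for $G_0$ by induction on $N$, shows that $c$ belongs to a parameter
\[ \boxplus_j\,(\psi_j\boxplus\psi_j^\star)\boxplus\psi_0\ \in\ \Psi(N)\smallsetminus\Psi_2(N). \]
By (Q3) the right side of (S) vanishes unless $c$ belongs to some $\psi\in\Psi(N)$. This proves part 1. It also shows that $\tr L_\psi(f)$ equals the right side of (S) if $G$ is anisotropic or if $\psi\in\Psi_2(N)$. Part 2 follows.

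Let $\psi\in\Psi_2(N)$ be generic with $r$ summands. Its factorizations through the groups $H$ are given by the eigenspaces of the elements $s\in S_\psi$. A pair $\{s,-s\}$ gives one factorization if $a\neq b$ and two if $a=b$. By (Q3) and the values of $\iota(G,H)$, each pair has total weight $2^{1-r}$. Using the two product formulas of \S\ref{sub:twists}, we get
\[ \tr L_\psi(f)=2^{-r}\sum_{s\in S_\psi}\prod_v\cT(\psi_v,s)(f_v). \]
Now insert \eqref{eq:fourier} and sum over $s$. At almost all places only $\chi_v=1$ contributes, by (Q1).
\end{proof}

\section{Chapter 3: Globalization and the $p$-adic classification}

In this chapter $E/F$ is a quadratic extension of $p$-adic fields, and the parameters over $F$ are bounded. We recall some harmonic analysis \cite{Kaz,Clo}. The center of $G(F)$ is compact. Give each elliptic torus volume $1$, and let $\<\alpha,\beta\>_{\mathrm{ell}}$ be the integral of $\alpha\bar\beta$ over the elliptic regular conjugacy classes, weighted by the Weyl discriminant. The characters $\Theta_\pi$ of the discrete series are orthonormal for this product. Each such $\pi$ has a pseudo-coefficient $f_\pi$. Its regular orbital integrals are $\overline{\Theta_\pi}$ on the elliptic set and zero elsewhere. Its trace is $1$ on $\pi$, and is $0$ on the other irreducible tempered representations and on all properly induced representations. Finally $f_\pi(1)$ is the formal degree $d(\pi)>0$.

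\subsection{Globalization of a discrete parameter}

By weak approximation we fix a quadratic extension of number fields $\dot E/\dot F$ and two places $u,w$ of $\dot F$ with the following properties. We have $\dot E_u/\dot F_u=E/F$ and $\dot E_w/\dot F_w=\C/\R$, and all other archimedean places split. We choose a global additive character which differs at $u$ from the given one by a square, so that it defines the same Whittaker datum.

\begin{lem}\label{lem:glob}
Let $\phi_u$ and $\phi_w$ be discrete parameters of $U(n)$ at $u$ and $w$. There is a cuspidal representation $\rho$ of $\GL_n(\A_{\dot E})$, conjugate self-dual of sign $(-1)^{n-1}$, with these local parameters.
\end{lem}

\begin{proof}
This is the usual argument with the trace formula for a compact quotient. Let $\dot G$ be a pure inner twist of $U(n)$ which is trivial at $u$ and compact at $w$; the product formula can be corrected at a third non-split place. For $v=u,w$, Theorem \ref{thm:local} is known, and we let $f_v$ be a pseudo-coefficient of a member of $\Pi_{\phi_v}$. At one split finite place $x$, let $f_x$ be a supercuspidal matrix coefficient of $\GL_n$ with $f_x(1)\ne0$, cut off to the set $|\det|=1$. Elsewhere take any $f_v$ with $f_v(1)\neq0$.

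The rational elements meeting the support of $f$ up to conjugacy are semisimple and have only finitely many characteristic polynomials. After shrinking the support at one more finite place, only the identity contributes to the trace formula. So $f$ has nonzero trace on $L^2(\dot G(\dot F)\backslash\dot G(\A_{\dot F}))$, and hence on some $L_\psi$.

Each term in part 2 of Proposition \ref{pro:tf} contains as a factor the trace of $f_x$ on the local component of $\psi$. Since $f_x$ annihilates properly induced representations, $\psi$ is a single cuspidal representation $\rho$. Then \eqref{eq:global} shows that $\Theta(\rho_v,\chi_v)(f_v)\neq0$ for some $\chi_v$, for $v=u,w$. If $\rho_v$ were not discrete, $\Theta(\rho_v,\chi_v)$ would be a summand of a tempered, properly induced representation, or be itself properly induced, or be zero, and $f_v$ would annihilate it. So $\rho_v$ is discrete, and $\rho_v=\phi_v$ by the disjointness of packets.
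\end{proof}

\subsection{Positivity}

\begin{pro}\label{pro:pos}
For $\chi\in\Irr(S^\natural_\phi,\chi_z)$, the distribution $\Theta(\phi,\chi)$ is the character of an admissible unitary representation of $G(F)$, possibly zero or of infinite length.
\end{pro}

\begin{proof}
By \eqref{eq:ind} we may assume that $\phi=\phi_1\oplus\dots\oplus\phi_r$ with good summands $\phi_i$, not necessarily distinct. Put $n_i=\dim\phi_i$. Choose $N$ distinct conjugate self-dual characters of $\C^\times$ of sign $(-1)^{N-1}$, and divide them into blocks of sizes $n_i$. Apply Lemma \ref{lem:glob} after twisting by a Hecke character of sign $(-1)^{N-n_i}$, and twist back. We obtain a cuspidal $\rho_i$ of sign $(-1)^{N-1}$ whose parameter is $\phi_i$ at $u$ and the $i$-th block at $w$. Then $\psi=\boxplus_i\rho_i$ lies in $\Psi_2(N)$, and $\psi_w$ is discrete. The map $S_\psi\to S^\natural_\phi$ is surjective, and $S_\psi\to S^\natural_{\psi_w}$ is injective.

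Choose a character $\chi_w$ of $S^\natural_{\psi_w}$ with the same pull-back to $S_\psi$ as $\chi$. By (R) there is a pure inner twist $z_w$ on which $\Theta(\psi_w,\chi_w)$ is an irreducible representation. Since $\chi_w(-1)=\chi(-1)$, there is a global pure inner twist $\dot G$ which is $z$ at $u$, is $z_w$ at $w$, and is trivial elsewhere. Put $\chi_v=1$ for $v\neq u,w$. Theorem \ref{thm:local} is known at every $v\neq u$, and $\Theta(\psi_v,\chi_v)$ is a nonzero standard module there.

Let $S$ be a finite set of places containing $u$ and the archimedean places, outside which everything is unramified. Let $L$ be the space of vectors in $L_\psi$ which are spherical outside $S$. Its trace is given by \eqref{eq:global}, now a finite sum of products over $S$. The archimedean factors of all the terms have the same infinitesimal character. Let $\zeta$ be an element of the center of the enveloping algebra which this character annihilates, and let $h$ be a test function. Applying \eqref{eq:global} to $(\zeta h)^**(\zeta h)$ gives $L(\zeta h)=0$. So $L$ has an infinitesimal character, and it is admissible by Harish-Chandra's finiteness theorem. We may therefore compare the coefficients of irreducible characters in \eqref{eq:global}.

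For $v\in S\smallsetminus\{u\}$ let $\pi'_v$ be the Langlands quotient of $\Theta(\psi_v,\chi_v)$, and put $\pi'=\bigotimes_v\pi'_v$. The other composition factors of a standard module have strictly smaller exponents \cite[IV.4.13, XI.2.13]{BW}. Hence $\pi'_v$ occurs once in $\Theta(\psi_v,\chi_v)$, and does not occur in $\Theta(\psi_v,\chi'_v)$ for $\chi'_v\neq\chi_v$. The coefficient of $\pi'$ on the right side of \eqref{eq:global} is thus the sum of the $\Theta(\phi,\chi')$ for which $\chi'\chi_w$ is trivial on $S_\psi$. By surjectivity the only such $\chi'$ is $\chi$. So $\Theta(\phi,\chi)$ is the character of $G(F)$ on the multiplicity space of $\pi'$ in $L$.
\end{proof}

\subsection{Non-vanishing}\label{sub:nonvan}

We recall the description of elliptic conjugacy classes in unitary groups. Let $\delta^*\in G^*(F)$ be elliptic regular, with centralizer $T$. Let $P_i$, $i\in I$, be the irreducible factors over $E$ of its characteristic polynomial. Then $H^1(F,T)=\{\pm1\}^I$. For $J\subset I$ let $\kappa_J$ be the product of the coordinates in $J$. The invariant $\inv(\delta^*,\delta)$ is a bijection onto $H^1(F,T)$ from the set of conjugacy classes $\delta$, in both pure inner twists together, which are stably conjugate to $\delta^*$. The value of $\kappa_I$ tells in which twist $\delta$ lies. In particular each twist contains $2^{|I|-1}$ of these classes.

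Let $s\in S_\phi$ be an involution of type $(a,b)$, meaning that its eigenspaces $\phi^+,\phi^-$ have dimensions $a,b$. Here we allow $a<b$. Let $\Sigma_s$ be the stable character of $\phi^H$ on $H=U(a)\times U(b)$. The stable classes of $H$ matching $\delta^*$ are the classes $\gamma_J$ with characteristic polynomials $(\prod_{i\notin J}P_i,\prod_{i\in J}P_i)$, where $J$ runs over the subsets of total degree $b$. By \eqref{eq:tf} and the Weyl integration formula, $\cT(\phi,s)$ is a locally integrable function, and
\begin{equation}\label{eq:elliptic}
e(G)\,\cT(\phi,s)(\delta)=\sum_J c_J\,\kappa_J(\inv(\delta^*,\delta))\,\Sigma_s(\gamma_J).
\end{equation}
The numbers $c_J$ are nonzero and depend only on $\delta^*$ and $J$, once an $L$-embedding is fixed for each $(a,b)$.

\begin{pro}\label{pro:nonzero}
For every $\chi\in\Irr(S^\natural_\phi,\chi_z)$ we have $\Theta(\phi,\chi)\neq0$.
\end{pro}

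\begin{proof}
Write $\phi=\tau\oplus\phi_0\oplus\tau^\star$, where $\phi_0$ consists of the good summands of $\phi$, each taken once or twice. If $z$ is nontrivial, then $\chi(-1)=-1$, so $\phi_0\neq0$. Hence the Levi subgroup in \eqref{eq:ind} transfers. By Proposition \ref{pro:pos} we may assume that $\phi=\phi_0$.

Represent each element of $S^\natural_\phi$ by the involution $s$ which is $\pm1$ in each factor $\mathrm O(1)$, and is $1$ or $\mathrm{diag}(1,-1)$ in each factor $\mathrm O(2)$. The resulting pairs $(\phi^+,\phi^-)$ are distinct, and at least one of them is a discrete parameter of its group $H$. On the elliptic set the functions $\Sigma_s$ of the non-discrete pairs vanish. Those of the discrete pairs of a given type are nonzero and mutually orthogonal, by (Q1). So there are a type $(a,b)$ and a $G$-regular elliptic $\gamma\in H(F)$ such that
\[ \sum_{s\text{ of type }(a,b)}\chi(s)\,\Sigma_s(\gamma)\neq0. \]
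Write $\gamma=\gamma_J$ for a suitable $\delta^*$. View $e(G)\sum_s\chi(s)\cT(\phi,s)(\delta)$, for $\delta$ in both twists, as a function on $H^1(F,T)$. By \eqref{eq:elliptic} its Fourier coefficient at $\kappa_J$ is nonzero. So $\sum_s\chi(s)\cT(\phi,s)$ is nonzero on one of the twists. By \eqref{eq:equiv} it vanishes on the twist $z'$ with $\chi_{z'}(-1)\neq\chi(-1)$. On the twist $z$ it equals $|S^\natural_\phi|\,\Theta(\phi,\chi)$.
\end{proof}

\subsection{Transfer of the Plancherel formula}

Put
\[ \Theta_\phi=\cT(\phi,1)=\bigoplus_\chi\Theta(\phi,\chi). \]
This is a unitary representation by Proposition \ref{pro:pos}. Let $\Theta^*_\phi$ be its analogue for $G^*$, the sum of the members of Mok's packet. If $f^*$ is a transfer of $f$ to $G^*$, then $\Theta_\phi(f)=e(G)\Theta_\phi^*(f^*)$. For compatible Haar measures, Kottwitz \cite[\S3, Prop.~2]{Kot88} has shown that
\begin{equation}\label{eq:kot}
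f^*(1)=e(G)f(1).
\end{equation}
Harish-Chandra's Plancherel formula \cite{Wal} reads
\begin{equation}\label{eq:HC}
f(1)=\sum_M c_M\int_{\Pi_2(M)}d(\sigma)\,\mu(\sigma)\,\tr\Ind(\sigma)(f)\,d\sigma.
\end{equation}
Here $M$ runs over the classes of Levi subgroups, $\Pi_2(M)$ is the unitary discrete series of $M(F)$, and $c_M>0$.

\begin{lem}\label{lem:planch}
For $G^*$, the density $d(\sigma)\mu(\sigma)$ depends only on the parameter of $\sigma$. It thus defines a positive measure $\nu$ on $\Phi_\bdd(N)$ with an atom at each discrete parameter, and
\begin{equation}\label{eq:planch}
f(1)=\int\Theta_\phi(f)\,d\nu(\phi),\qquad f\in\cH(G).
\end{equation}
\end{lem}

\begin{proof}
By (Q2), the first assertion reduces to $d(\pi)=d(\pi')$ for two members of a discrete packet of a quasi-split unitary group. By (Q1), $\Theta_\pi-\Theta_{\pi'}$ is a linear combination of the $\cT(\phi,s)$ with $s\neq\pm1$. For these $s$ the sets $J$ in \eqref{eq:elliptic} are nonempty and proper, so $\kappa_J$ is nontrivial on the kernel of $\kappa_I$. Hence $\Theta_\pi-\Theta_{\pi'}$ sums to zero over each elliptic stable class of $G^*$. So the zero function is a transfer of $f_\pi-f_{\pi'}$, and \eqref{eq:kot} gives $d(\pi)=d(\pi')$.

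Formula \eqref{eq:HC} for $G^*$ now reads $f^*(1)=\int\Theta^*_\phi(f^*)\,d\nu(\phi)$. Multiply by $e(G)$ and use \eqref{eq:kot}.
\end{proof}

\subsection{Proof of the local theorem}

Let $n(\phi)$ be the order of the quotient of $S^\natural_\phi$ by the image of $-1$. By (Q1), $\Theta^*_\phi$ is a sum of $n(\phi)$ distinct irreducible representations. The image of $-1$ in $S^\natural_\phi$ is nontrivial exactly when some good summand has odd multiplicity, that is, when the minimal Levi subgroup of $\phi$ has $N_0>0$. So $\Irr(S^\natural_\phi,\chi_z)$ has $n(\phi)$ elements if $\phi$ is relevant, and is empty otherwise.

Let $\phi$ be relevant. By Propositions \ref{pro:pos} and \ref{pro:nonzero}, $\Theta_\phi$ is a direct sum of $n(\phi)$ nonzero unitary representations. Therefore the equality
\begin{equation}\label{eq:count}
\dim\End_{G(F)}(\Theta_\phi)=n(\phi)
\end{equation}
implies that the $\Theta(\phi,\chi)$ are irreducible and distinct. We then take them as the members of $\Pi_\phi$, and parts 1 and 2 of Theorem \ref{thm:local} follow from \eqref{eq:fourier}. It remains to prove \eqref{eq:count}, temperedness, and part 3. We first treat discrete parameters, for all $N$.

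\begin{pro}\label{pro:disc}
For $\phi\in\Phi_2(N)$, the constituents of $\Theta_\phi$ are square-integrable and \eqref{eq:count} holds. Each discrete series representation of $G(F)$ occurs for exactly one such $\phi$.
\end{pro}

\begin{proof}
Let $\pi$ be a constituent of $\Theta_\phi$, and apply \eqref{eq:planch} to $h^**h$. The integrand is nonnegative, so the Hilbert--Schmidt norm of $\pi(h)$ satisfies
\[ \nu(\{\phi\})\,\|\pi(h)\|_{\mathrm{HS}}^2\le\|h\|_{L^2}^2,\qquad h\in\cH(G). \]
Thus integration against a matrix coefficient of $\pi$ is a bounded linear form on $L^2(G(F))$, and $\pi$ is square-integrable.

The multiplicity in $\Theta_\phi$ of any discrete series representation $\pi$ is therefore
\[ m(\pi,\phi)=\Theta_\phi(f_\pi)=\<\Theta_\phi,\Theta_\pi\>_{\mathrm{ell}}. \]
The functions $\Theta_\phi$ and $e(G)\Theta^*_\phi$ agree on stably conjugate elements. By \S\ref{sub:nonvan}, each elliptic stable class contains equally many conjugacy classes in $G$ and in $G^*$. So for $\phi,\phi'\in\Phi_2(N)$ we have
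\[ \<\Theta_\phi,\Theta_{\phi'}\>_{\mathrm{ell}}=\<\Theta^*_\phi,\Theta^*_{\phi'}\>_{\mathrm{ell}}=\begin{cases}n(\phi),&\phi=\phi',\\0,&\phi\neq\phi'.\end{cases} \]
By Bessel's inequality $\Theta_\phi$ has finite length. The left side is then $\sum_\pi m(\pi,\phi)m(\pi,\phi')$. This gives \eqref{eq:count} and disjointness.

Finally let $\pi$ be any discrete series representation. For non-discrete $\phi$ we have $\Theta_\phi(f_\pi)=0$, by Lemma \ref{lem:descent}. So \eqref{eq:planch} gives $0<d(\pi)=\sum_\phi\nu(\{\phi\})\,m(\pi,\phi)$, and $\pi$ occurs for some discrete $\phi$.
\end{proof}

\begin{pro}\label{pro:temp}
For every relevant $\phi\in\Phi_\bdd(N)$, the representation $\Theta_\phi$ is tempered and \eqref{eq:count} holds. Each irreducible tempered representation of $G(F)$ occurs for exactly one $\phi$.
\end{pro}

\begin{proof}
Write $\phi=\tau\oplus\phi_0\oplus\tau^\star$ with $\phi_0$ discrete, possibly zero. Let $\tau_1,\dots,\tau_k$ be the irreducible summands of $\tau$, and let $M=\prod_i\GL_{k_i}(E)\times G_0$ be the corresponding Levi subgroup. By Lemma \ref{lem:descent} and Proposition \ref{pro:disc},
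\[ \Theta_\phi=\bigoplus_\sigma\Ind(\sigma),\qquad \sigma=\pi_{\tau_1}\otimes\dots\otimes\pi_{\tau_k}\otimes\sigma_0, \]
where $\sigma_0$ runs over the $n(\phi_0)$ members of $\Pi_{\phi_0}$. There is the same decomposition for $G^*$, with terms $\Ind(\sigma^*)$.

Every irreducible tempered representation occurs in the representation induced from a square-integrable pair $(M,\sigma)$, which is unique up to conjugacy \cite[Prop.~III.4.1]{Wal}. The Weyl group $W(M)$ permutes the $\tau_i$, replaces some of them by $\tau_i^\star$, and fixes $\sigma_0$. Together with Proposition \ref{pro:disc} for $G_0$, this proves the last assertion and shows that the summands $\Ind(\sigma)$ are pairwise disjoint. It also shows that $\sigma$ and $\sigma^*$ have the same stabilizer in $W(M)=W(M^*)$. Since \eqref{eq:count} holds for $G^*$, it is enough to prove
\begin{equation}\label{eq:R}
\dim\End(\Ind(\sigma))=\dim\End(\Ind(\sigma^*)).
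\end{equation}

We now know that \eqref{eq:planch} expands $f(1)$ in the characters $\Ind(\sigma)$, with $\sigma$ running once through $\Pi_2(M)$ and with the positive density $c_{M^*}d(\sigma^*)\mu(\sigma^*)$. Almost all of these induced representations are irreducible, and the Plancherel measure is unique. So this density coincides with the one in \eqref{eq:HC}, both being continuous and $W(M)$-invariant. It follows that, as $\lambda$ runs over the unitary unramified characters of $M(F)$, the functions $\mu(\sigma_\lambda)$ and $\mu(\sigma^*_\lambda)$ differ by a positive constant factor.

We have $\mu=\prod_\alpha\mu_\alpha$, the product of the rank one functions over the positive reduced roots. The Knapp--Stein dimension theorem \cite{Sil} states that $\dim\End(\Ind(\sigma))$ is the index, in the stabilizer of $\sigma$, of the subgroup generated by the reflections in the roots $\alpha$ with $\mu_\alpha(\sigma)=0$. Each $\mu_\alpha(\sigma_\lambda)$ is a nonzero analytic function of $\<\lambda,\alpha^\vee\>$ alone. Hence $\mu_\alpha(\sigma)=0$ if and only if $\mu(\sigma_\lambda)$ vanishes identically on the hyperplane $\<\lambda,\alpha^\vee\>=0$. These roots are therefore the same for $\sigma$ and for $\sigma^*$, and \eqref{eq:R} follows.
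\end{proof}

This completes the proof of Theorem \ref{thm:local}.

\section{Chapter 4: Proof of the global theorem}

\subsection{Non-discrete generic parameters}

Let $F$ be global. The first assertion of Theorem \ref{thm:global} is part 1 of Proposition \ref{pro:tf}. Since Theorem \ref{thm:local} is now known at every place, part 2 of the theorem is a restatement of \eqref{eq:global}. Part 1 is the following proposition.

\begin{pro}
If $\psi=\boxplus_i\,\ell_i\rho_i\in\Psi(N)$ is generic and $L_\psi\neq0$, then $\psi\in\Psi_2(N)$.
\end{pro}

\begin{proof}
We first show that $L_\psi$ is cuspidal, by an argument familiar from \cite[\S4]{GI}. A residual representation is a subquotient of a representation induced from
\[ \sigma_1|\cdot|^{t_1}\otimes\dots\otimes\sigma_m|\cdot|^{t_m}\otimes\pi_0, \]
where the $\sigma_j$ and $\pi_0$ are unitary cuspidal and the real numbers $t_j$ are not all zero \cite[I.4.11]{MW95}. By (JL) and part 1 of Proposition \ref{pro:tf}, its Satake classes are those of an isobaric sum with a non-unitary cuspidal summand. By \cite{JS} they are not those of $\psi$.

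So let $\pi\subset L_\psi$ be irreducible and cuspidal. Let $\rho$ be a summand of $\psi$, of multiplicity $\ell$. By (JL) there is a unitary cuspidal representation $\sigma$ of some $\GL_k(D)$ with the Satake classes of $\rho[b]$. Adding $k$ hyperbolic planes to the Hermitian space of $G$, we obtain a unitary group with maximal Levi subgroup $\GL_k(D)\times G$. Let $M(s)$ be the unnormalized global intertwining operator for $\sigma|\cdot|^s\otimes\pi$, which appears in the constant term of the Eisenstein series. By Langlands \cite[IV.1.11, IV.3.12]{MW95}, a pole of $M(s)$ at a real point $s>0$ is simple, and can occur only if $\sigma$ is conjugate self-dual.

Take a factorizable section which is spherical outside a large finite set $S$. The Gindikin--Karpelevich formula \cite{Lan71} shows that $M(s)$ acts on it through the local operators $M_v(s)$ for $v\in S$, multiplied by
\begin{equation}\label{eq:GK}
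\frac{L^S(s-\frac{b-1}2,\rho\times\psi^\vee)}{L^S(s+\frac{b+1}2,\rho\times\psi^\vee)}\cdot\frac{L^S(2s,\rho[b],\mathrm{As}^\pm)}{L^S(2s+1,\rho[b],\mathrm{As}^\pm)}.
\end{equation}
The first quotient is $L^S(s,\rho[b]\times\psi^\vee)/L^S(s+1,\rho[b]\times\psi^\vee)$ after telescoping. The sign in the second is immaterial.

Consider the point $s_0=(b+1)/2$. The function $L^S(s,\rho\times\rho_i^\vee)$ has a simple pole at $s=1$ if $\rho_i\cong\rho$, and is finite and nonzero there otherwise \cite{JS,Sha81}. So the first numerator in \eqref{eq:GK} has a pole of order $\ell$ at $s_0$. The Satake eigenvalues of a unitary cuspidal representation at a place with residue cardinality $q$ have absolute value at most $q^{1/2-\epsilon}$, for a fixed $\epsilon>0$ \cite{LRS}. Hence the other three Euler products converge absolutely for $\mathrm{Re}\,s>s_0-\epsilon/2$, and they are finite and nonzero at $s_0$.

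The local operators $M_v(s)$ do not vanish at $s_0$. Indeed, on a suitable section supported in the open Bruhat cell, the value of the intertwining integral at the identity is a nonzero vector independent of $s$. At archimedean places we pass to $K$-finite sections by density. We can therefore choose the section at $S$ so that the pole of \eqref{eq:GK} is not cancelled, and $M(s)$ has a pole of order at least $\ell$ at $s_0$.

It follows that $\ell=1$ and that $\sigma$, hence also $\rho$, is conjugate self-dual. Since $\psi\in\Psi(N)$ and $\ell$ is odd, $\rho$ has sign $(-1)^{N-1}$. This holds for every summand of $\psi$, so $\psi\in\Psi_2(N)$.
\end{proof}

\end{document}
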